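\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,enumerate}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{defns}[thm]{Definitions}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\co}{\colon}
\newcommand{\sbs}{\subset}
\newcommand{\vphi}{\varphi}
\newcommand{\veps}{\varepsilon}
\newcommand{\htop}{h_{\mathrm{top}}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Area}{\operatorname{Area}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\rmd}{\,\mathrm{d}}
\newcommand{\bQ}{\overline{Q}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}

\title{Teichm\"uller maps out of periodic orbits}
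\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be a surface homeomorphism of finite entropy. It is shown that the pseudo-Anosov representatives of $f$ relative to an increasing sequence of finite invariant sets converge, along a subsequence, to a quasiconformal map which realizes all of the corresponding braid types. If $f$ is smooth with positive entropy and the sets become dense among its periodic points, then the limit is a Teichm\"uller map of an integrable measurable quadratic differential, has the same entropy as $f$, and is conjugate to $f$ almost everywhere with respect to a measure of maximal entropy. On the sphere no irreducibility hypothesis is needed. This answers a question of Sullivan, in a measurable sense and up to passing to subsequences.
\end{abstract}

\maketitle

\section{Introduction}

A theorem of Milnor and Thurston~\cite{MT} associates to each multimodal interval map of positive entropy a model with constant slope and the same entropy. On surfaces, the maps of constant slope are Thurston's pseudo-Anosov maps~\cite{Thu}. There are only countably many of these, so the models for general surface diffeomorphisms have to be sought among their limits.

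Sullivan proposed a way to do this, which is recorded by de Carvalho and Hall in the introduction to~\cite{O1}. Let $f\co S\to S$ be a chaotic surface homeomorphism, a H\'enon map for instance, and let $Q_1\sbs Q_2\sbs\cdots$ be finite invariant sets which exhaust its periodic orbits. Relative to $Q_n$, the map $f$ is typically isotopic to a pseudo-Anosov map $\vphi_n$. Can one pass to a limit of the $\vphi_n$, and does the limit contain all of the dynamics of $f$? The hope expressed in~\cite{O1} is that such limits are Teichm\"uller maps of integrable quadratic differentials, and lead to a two-dimensional Milnor--Thurston theorem.

This question motivated the theory of paper surfaces~\cite{O1,O2}, in which limits are obtained from a uniform modulus of continuity for uniformizing maps. That method needs an explicit description of the flat surfaces on which the $\vphi_n$ are defined, and it was carried out in~\cite{O1} for one sequence of periodic orbits of Smale's horseshoe. In this paper the question is treated without any such description. The following statements summarize the main theorems when $f$ is pseudo-Anosov relative to every $Q_n$.

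\bigskip
\noindent\textbf{Limit Theorem (Theorem~\ref{thm:limit})}\,\, \emph{If $f$ has finite entropy, then a subsequence of the $\vphi_n$ converges uniformly to a quasiconformal homeomorphism $\vphi$ of a closed Riemann surface. The limit realizes the braid types of all of the $Q_n$ simultaneously, and}
\[\htop(\vphi)=\tfrac12\log K(\vphi)=\lim\htop(\vphi_n).\]

\medskip
\noindent\textbf{Teichm\"uller Structure Theorem (Theorem~\ref{thm:main})}\,\, \emph{Let $f$ be a $C^\infty$ diffeomorphism of entropy $\log\lambda>0$, let $\mu$ be an ergodic measure of maximal entropy, and let $\bigcup Q_n$ be dense in the set of periodic points. Then every such limit $\vphi$ has entropy $\log\lambda$, and is a Teichm\"uller map with stretch factor $\lambda$ of an integrable measurable quadratic differential $q$. The correspondence between periodic points extends by continuity, at $\mu$-almost every point, to a conjugacy from $(f,\mu)$ to $(\vphi,|q|)$.}
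\bigskip

On the sphere the assumption that the isotopy classes are pseudo-Anosov can be dropped, provided that $\vphi_n$ is taken to be a suitable pseudo-Anosov component of an iterate of $f$. The second theorem therefore applies to \emph{every} orientation-preserving $C^\infty$ diffeomorphism of the sphere with positive entropy. It is also shown that the invariant foliations of the $\vphi_n$ converge in measure to the directions of $q$, and that $q$ has flat coordinates which are determined by $f$ and $\mu$.

It should be made clear what is not proved. It is not shown that the whole sequence $(\vphi_n)$ converges, that $q$ is non-zero almost everywhere, or that the conjugacy extends to a continuous map on all of $S$.

\medskip
Teichm\"uller models were constructed in~\cite{ugpa} for post-critically finite tent maps. Boyland, de Carvalho and Hall~\cite{BCH} completed these to a family of measurable pseudo-Anosov maps, and asked whether any quasiconformal structure survives in that generality. For general diffeomorphisms the known models carry no conformal structure. They include the zero-entropy quotient of de Carvalho and Paternain~\cite{CP} and, in positive genus, the essential factor of Garc\'ia-Sassi and Tal~\cite{GT}, whose measure of maximal entropy is studied in~\cite{CGLT}. That the entropy of a smooth surface diffeomorphism is the supremum of the entropies of its braid types follows from Katok's horseshoes~\cite{Katok}: see Boyland~\cite{Boy1} and Alves--Meiwes~\cite{AM}. The idea of detecting horseshoes by nearby periodic orbits is used here too.

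The proof of the second theorem compares two estimates for the iterates of a closed curve. Quasiconformality bounds the length of the $k$th iterate of a typical curve above by a multiple of $\lambda^k$. Sarig's Markov partition~\cite{Sarig} bounds below, again by a multiple of $\lambda^k$, the number of times that it must cross a fixed quadrilateral. The lower bound depends only on isotopy classes relative to the $Q_n$, and so passes from $f$ to $\vphi$. Because the two rates agree up to a constant factor, the comparison gives a modulus of continuity for the map which sends periodic points of $\vphi$ to the flat coordinates of the corresponding points of $f$. The rest of the theorem is deduced from this comparison.

\medskip
Section~\ref{sec:background} collects background material. Section~\ref{sec:entropy} contains two results about iterates of quasiconformal maps, including the sharp inequality $\htop\le\frac12\log K$. The limits are constructed in Section~\ref{sec:limits}, and their Teichm\"uller structure is established in Section~\ref{sec:structure}.

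\section{Background}
\label{sec:background}

Throughout, $S$ is a closed connected oriented surface, homeomorphisms preserve orientation, and a \emph{curve} is a simple closed curve. General references are~\cite{LV} for quasiconformal maps and~\cite{FM,Iv} for mapping classes.

\subsection{Quasiconformal maps}

A closed Riemann surface $X$ is given a conformal metric of constant curvature. Integrals over subsets of $X$ are with respect to its area, and $|\gamma|\in[0,\infty]$ denotes the length of a curve. A quasiconformal map $\vphi\co X\to X$ belongs to $W^{1,2}$ and preserves null sets. Its Jacobian $J_\vphi$ and pointwise distortion $K_\vphi$ satisfy $\|D\vphi\|^2=K_\vphi J_\vphi$, and the essential supremum of $K_\vphi$ is denoted $K(\vphi)$.

A sequence of self-maps of $X$ with $\limsup K(\psi_n)\le K$ has a subsequence converging uniformly to a $K$-quasiconformal map, provided, when $X$ is a sphere, that the $\psi_n$ preserve a fixed finite set of at least three points.

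\begin{defn}[Teichm\"uller map]
Let $q$ be a measurable quadratic differential on $X$ with $0<\int|q|<\infty$. A quasiconformal map $\vphi\co X\to X$ is a \emph{Teichm\"uller map of $q$} with \emph{stretch factor} $\Lambda>1$ if, almost everywhere,
\[\vphi^*|\Re\sqrt q|=\Lambda\,|\Re\sqrt q|\qquad\text{and}\qquad\vphi^*|\Im\sqrt q|=\Lambda^{-1}\,|\Im\sqrt q|.\]
\end{defn}

Holomorphy of $q$ is not required, since the poles of approximating differentials may become dense. The next lemma is a form of a theorem of Strebel~\cite{St}.

\begin{lem}
\label{lem:strebel}
Suppose that $\psi_n\to\vphi$ uniformly, that $\limsup K(\psi_n)\le K$, and that $\vphi$ is quasiconformal with $K_\vphi=K$ on a set $E$. Then $D\psi_n\to D\vphi$ in measure on $E$.
\end{lem}
\begin{proof}
Work in charts, on a small compact set $E'\sbs E$, and use the Hilbert--Schmidt norm. Then $D\psi_n\to D\vphi$ weakly in $L^2$, and
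\begin{align*}
\limsup\int_{E'}|D\psi_n|^2&\le(K+K^{-1})\limsup\Area\psi_n(E')\\
&\le(K+K^{-1})\Area\vphi(E')=\int_{E'}|D\vphi|^2.
\end{align*}
The convergence is therefore strong in $L^2(E')$.
\end{proof}

\subsection{Mapping classes}

Let $Q\sbs S$ be finite, with $\chi(S\setminus Q)<0$. A curve in $S\setminus Q$ is \emph{essential} if it does not bound a disk containing at most one point of $Q$. Geometric intersection number relative to $Q$ is denoted $i(\cdot,\cdot)$. The canonical reducing curves of a mapping class $\theta$ of $(S,Q)$ cut $S$ into \emph{components}, on each of which the first return of $\theta$ is periodic or pseudo-Anosov. The following standard facts will be used.

\begin{enumerate}[(M1)]
\item A pseudo-Anosov class with stretch factor $\Lambda$ is represented, on a suitable Riemann surface, by a Teichm\"uller map of a meromorphic quadratic differential. This map has distortion $\Lambda^2$ and entropy $\log\Lambda$, and no homeomorphism in the class has smaller entropy~\cite{Bers,Handel,Boy2}.
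\item Let $\Sigma$ be an invariant pseudo-Anosov component, $\alpha$ an essential non-peripheral curve in $\Sigma$, and $\gamma$ an essential curve which cannot be isotoped off $\Sigma$. Then $i(\theta^j\alpha,\gamma)\to\infty$ as $|j|\to\infty$, so that $\gamma$ is not periodic. If a curve can be isotoped off every pseudo-Anosov component, then the intersection numbers of its iterates with a fixed arc grow at most linearly.
\item Consider two finite families, each made of disjoint essential curves and properly embedded arcs in $S\setminus Q$, with no two members isotopic. If the families are transverse and form no bigons or half-bigons, then they are \emph{in minimal position}. In this case, for any complete hyperbolic metric of finite area, a single isotopy of $(S,Q)$ makes all of their members geodesic.
\end{enumerate}

The proof of the following lemma is that of Bers~\cite{Bers}. Here $\cT(S,Q)$ is Teichm\"uller space, with the Teichm\"uller metric $d_\cT=\frac12\inf\log K$.

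\begin{lem}
\label{lem:proper}
Let $\theta$ be pseudo-Anosov and $C>0$. Then the set of $\sigma\in\cT(S,Q)$ with $d_\cT(\sigma,\theta\sigma)\le C$ lies within bounded distance of a single $\theta$-orbit.
\end{lem}
\begin{proof}
If $\gamma$ is a simple closed geodesic of length $\ell$ in $\sigma$, then $\theta^j\gamma$ has length at most $e^{2Cj}\ell$ by Wolpert's inequality. Were $\ell$ very small, a large number of these geodesics would be pairwise disjoint or equal by the collar lemma, and $\gamma$ would be periodic. So $\ell$ is bounded below. By Mumford's compactness theorem $\sigma=\beta\sigma'$, where $\beta$ is a mapping class and $\sigma'$ lies in a fixed compact set.

Since $\beta^{-1}\theta\beta$ moves $\sigma'$ by at most $C$, it belongs to a finite set. Hence $\beta$ lies in one of finitely many right cosets of the centralizer of $\theta$, and this centralizer contains $\langle\theta\rangle$ with finite index~\cite{Iv}.
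\end{proof}

\section{Entropy and distortion}
\label{sec:entropy}

Gromov~\cite{Gromov} bounded the entropy of a quasiregular map by estimating the volume of the graph of its iterates: see~\cite{KOPS} for a detailed account. For surface homeomorphisms his bound is $2\log K$. The same method, with a topological lower bound for the area of balls, gives the sharp constant.

\begin{thm}
\label{thm:entropy}
If $\vphi\co X\to X$ is $K$-quasiconformal, then $\htop(\vphi)\le\frac12\log K$.
\end{thm}
\begin{proof}
Embed $X$ smoothly in $\R^N$ and measure distances there. There are $C_1\ge1$ and $r_0>0$ such that every curve of diameter $r\le r_0$ bounds a unique disk of diameter at most $C_1r$, its \emph{small disk}. By uniform continuity $r_0$ can be chosen so that, whenever a curve and its image under $\vphi$ both have diameter at most $r_0$, the small disk of the one is mapped to that of the other.

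Fix a small $\veps>0$ and an integer $k\ge1$, and put $r=\veps/(100C_1\sqrt{2k+1})$. The map $F=(\vphi^j)_{|j|\le k}\co X\to\R^{N(2k+1)}$ has Dirichlet energy $O(kK^k)$. Smooth its coordinates, other than the one with $j=0$, to obtain an embedding $F'$ with $|F'-F|\le r$ and energy $O(kK^k)$. The area of $F'(X)$ is at most this energy.

Let $x\in X$, let $t\in(\veps/2,\veps)$ be a regular value of $|F'-F'(x)|$, and let $W$ be the component of $\{|F'-F'(x)|<t\}$ containing $x$. Suppose that each boundary curve of $W$ has $F'$-image of length at most $r$. Then its images under $\vphi^j$, $|j|\le k$, have diameter at most $3r$, so its small disk has $F'$-image of diameter less than $\veps/2$ and does not contain $x$. Thus $X$ is the union of $W$ and these disks, and $\diam X\le3\veps$, which is false for small $\veps$.

By the coarea formula, every $\veps$-ball centered on $F'(X)$ therefore meets $F'(X)$ in area at least $\veps r/2$. A set whose $F$-image is $3\veps$-separated hence has at most $C(\veps)k^{3/2}K^k$ points. Since $F$ records $2k+1$ iterates, the result follows.
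\end{proof}

The next lemma shows that lengths can grow at the greatest possible rate only where the distortion of every iterate is maximal.

\begin{lem}
\label{lem:ergodic}
Let $\psi\co X\to X$ be $\kappa^2$-quasiconformal, and let $E$ be the set where $K_{\psi^k}=\kappa^{2k}$ for all $k\ge1$. There is a non-negative $\rho\in L^2(X)$, vanishing outside $E$, such that for either choice of sign and every Borel set $B$,
\[\limsup_{N\to\infty}\frac1N\sum_{k=1}^N\kappa^{-k}\int_B\|D\psi^{\pm k}\|\le\int_B\rho.\]
\end{lem}
\begin{proof}
The operator $Uv=(v\circ\psi)\sqrt{J_\psi}$ is unitary on $L^2(X)$, and $U^k1=\sqrt{J_{\psi^k}}$. By von Neumann's ergodic theorem, the forward and backward averages of these functions converge in $L^2$ to the same function $\rho_0\ge0$, and $\rho_0^2$ is the density of a finite invariant measure (possibly zero). Let $\rho=\rho_0\mathbf 1_E$.

The functions $t_k=\kappa^{-2k}K_{\psi^k}\le1$ satisfy $t_{j+k}\le t_j\cdot(t_k\circ\psi^j)$. They therefore decrease with $k$, and by Poincar\'e recurrence they tend to $0$ almost everywhere on $\{\rho_0>0\}\setminus E$. For $k\ge j$ one has $\kappa^{-k}\|D\psi^k\|\le\sqrt{t_j}\,U^k1$, so the upper limit for the positive sign is at most $\int_B\sqrt{t_j}\,\rho_0$. This tends to $\int_B\rho$ as $j\to\infty$.

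The same argument applies to $\psi^{-1}$ and the corresponding set $E^-$. Since $\psi^{-1}(E^-)\sbs E^-$, this set is invariant up to a $\rho_0^2$-null set. As $K_{\psi^k}=K_{\psi^{-k}}\circ\psi^k$, it is contained in $E$ up to a $\rho_0^2$-null set.
\end{proof}

\section{Limits of pseudo-Anosov sequences}
\label{sec:limits}

Let $f\co S\to S$ be a homeomorphism, let $Q_1\sbs Q_2\sbs\cdots$ be finite invariant sets, and write $Q_\infty=\bigcup Q_n$.

\subsection{Branches}

The purpose of this subsection is to allow reducible isotopy classes. If $f$ is pseudo-Anosov relative to every $Q_n$ then, in the notation below, $\Sigma_n=S$, $p=1$, $P_n=\bQ_n=Q_n$, and $\theta_n=g_n$ is the class of $f$.

\begin{defns}[Spanning component, carrying]
A \emph{spanning component} of $f$ relative to a finite invariant set $Q$ is a pseudo-Anosov component $\Sigma$ whose complement in $S$ is a union of disks. Equivalently, $\Sigma$ has the same genus as $S$, so that on the sphere every pseudo-Anosov component is spanning. A component $\Sigma'$ relative to $Q'\supset Q$ \emph{carries} $\Sigma$ if every curve in $\Sigma$ is isotopic relative to $Q$ to a curve in $\Sigma'$.
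\end{defns}

\begin{lem}
\label{lem:carry}
A spanning component $\Sigma$ relative to $Q$ is carried by exactly one component $\Sigma'$ relative to $Q'\supset Q$. This is a spanning component, whose period divides that of $\Sigma$. After an isotopy relative to $Q$, each complementary disk of $\Sigma'$ containing two or more points of $Q$ lies in a complementary disk of $\Sigma$.
\end{lem}
\begin{proof}
The reducing curves relative to $Q'$ are periodic relative to $Q$. By (M2), those which are essential relative to $Q$ can be isotoped off $\Sigma$. The others lie in disjoint disks, each containing at most one point of $Q$, which can be shrunk until they miss $\partial\Sigma$. The complement of these disks in $\Sigma$ is connected, and so lies in a single component $\Sigma'$. This component carries $\Sigma$, has the genus of $S$, and satisfies the last statement.

No other component carries $\Sigma$, since $\Sigma$ contains two curves which intersect essentially. The statement about periods follows. Finally, $\Sigma'$ contains a non-periodic curve, and so is pseudo-Anosov.
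\end{proof}

\begin{defn}[Branch]
A \emph{branch} is a sequence $(\Sigma_n)_{n\ge n_0}$ of spanning components relative to the $Q_n$, each carrying the one before. Its \emph{period} $p$ is the eventual value of their periods.
\end{defn}

Fix a branch and write $g=f^p$. After discarding initial terms it may be assumed that $n_0=1$ and that every $\Sigma_n$ has period $p$.

Enumerate $Q_\infty$ so that each $Q_n$ is an initial segment. Let $P_n$ consist of $Q_n\cap\Sigma_n$ together with the first point of $Q_n$ in each complementary disk of $\Sigma_n$. By Lemma~\ref{lem:carry}, $P_n\sbs P_{n+1}$. When each complementary disk is shrunk to its point of $P_n$, the map $g$ induces a pseudo-Anosov class $\theta_n$ of $(S,P_n)$. Let $\lambda_n$ be its stretch factor, and let $\vphi_n\co X_n\to X_n$ be any Teichm\"uller map which represents it as in (M1).

Let $N_m$ be the order of $g$ on $Q_m$. For $n\ge m$, each complementary disk of $\Sigma_n$ contains at most one point of $P_m$, so that
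\begin{equation}
\label{eq:power}
\theta_n^{N_m},\ \theta_m^{N_m}\text{ and }g^{N_m}\text{ define the same mapping class of }(S,P_m).
\end{equation}
By (M1), the sequence $(\log\lambda_n)$ is non-decreasing and is bounded by $\htop(g)$.

Now fix $m$, and consider those complementary disks of $\Sigma_n$ which contain two or more points of $Q_m$. By Lemma~\ref{lem:carry} their union decreases with $n$, up to isotopy relative to $Q_m$. Once the subsets of $Q_m$ which they contain stop changing, the union has a constant isotopy class $\cB_m$, which is $g$-invariant. The set $\bQ_m=Q_m\cap\bigcup_nP_n$ consists of $Q_m\setminus\cB_m$ and one point from each disk of $\cB_m$. When these disks are shrunk, $g$ induces a mapping class $g_m$ of $(S,\bQ_m)$. By construction, for all sufficiently large $n$,
\begin{equation}
\label{eq:forget}
\theta_n\text{ preserves }\bQ_m\sbs P_n\text{ and defines the class }g_m\text{ of }(S,\bQ_m).
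\end{equation}

\subsection{Existence of limits}

\begin{thm}
\label{thm:limit}
Suppose that $\htop(f)<\infty$, and fix a branch. There are a closed Riemann surface $X$ and a quasiconformal map $\vphi\co X\to X$ with the following properties.
\begin{enumerate}[a)]
\item Along a subsequence there are quasiconformal maps $e_n\co X_n\to X$ with $K(e_n)\to1$ and $e_n\vphi_ne_n^{-1}\to\vphi$ uniformly.
\item There are homeomorphisms $h_m\co S\to X$, with $h_{m+1}$ isotopic to $h_m$ relative to $\bQ_m$, such that $h_m^{-1}\vphi h_m$ represents $g_m$ for every $m$.
\item $\htop(\vphi)=\frac12\log K(\vphi)=\lim\log\lambda_n$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $\sigma_n\in\cT(S,P_n)$ be the point given by $X_n$, with a marking for which $\vphi_n$ represents $\theta_n$. Let $\pi_m$ denote the forgetful maps to $\cT(S,P_m)$, which do not increase distance. By~(\ref{eq:power}), for $n\ge m$,
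\begin{equation}
\label{eq:displacement}
d_\cT(\pi_m\sigma_n,\,\theta_m^{N_m}\pi_m\sigma_n)\le N_m\htop(g).
\end{equation}
Replacing $\sigma_n$ by its image under a power of $\theta_n^{N_1}$ changes only the marking. By Lemma~\ref{lem:proper}, it may therefore be assumed that $(\pi_1\sigma_n)$ is bounded.

It follows that $(\pi_m\sigma_n)_{n\ge m}$ is bounded for every $m$. Indeed, by~(\ref{eq:displacement}) and Lemma~\ref{lem:proper}, there are integers $j_n$ such that $\pi_m\sigma_n$ stays within bounded distance of $\theta_m^{N_mj_n}\sigma_m$. Applying $\pi_1$ shows that $\theta_1^{N_mj_n}\pi_1\sigma_m$ is bounded, and hence so is $(j_n)$.

Pass to a subsequence along which $\pi_m\sigma_n$ converges for every $m$. The limits are compatible under the forgetful maps, and so can be represented by compatible markings of a single Riemann surface $X$. Each $\bQ_m$ lies in some $P_{m'}$: let $h_m$ be the corresponding marking. A diagonal choice gives maps $e_n\co X_n\to X$ with $K(e_n)\to1$ which, for each $m$ and all large $n$, take the marking of $X_n$ to $h_m$ up to isotopy relative to $\bQ_m$.

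By~(\ref{eq:forget}), for all large $n$ the map $e_n\vphi_ne_n^{-1}$ preserves $h_m(\bQ_m)$ and represents $g_m$. If $S$ is a sphere then $\bQ_1\supset P_1$ has at least four points. So in all cases a further subsequence converges uniformly to a map $\vphi$ with $K(\vphi)\le\lim\lambda_n^2$. This proves a), and b) follows because isotopy classes relative to a finite set are closed under uniform convergence of homeomorphisms.

The map $\vphi^{N_m}$ represents $\theta_m^{N_m}$ relative to $h_m(P_m)$, so $\htop(\vphi)\ge\log\lambda_m$ for every $m$. Together with Theorem~\ref{thm:entropy}, this proves c).
\end{proof}

\begin{defns}[Limit, $\iota$, $\gamma^n$]
A map $\vphi$ as in Theorem~\ref{thm:limit}, together with the maps $e_n$ and $h_m$, is called a \emph{limit} of the branch. Define $\iota\co Q_\infty\to X$ to be equal to $h_m$ on $\bQ_m$, and to be constant on the points of $Q_m$ in each disk of $\cB_m$. Then $\iota\circ g=\vphi\circ\iota$.

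If $\gamma$ is a curve in $X\setminus\iota(Q_\infty)$, then $h_n^{-1}(\gamma)$ can be isotoped off $\cB_n$ relative to $\bQ_n$. The class of the resulting curve relative to $Q_n$ is well defined, and is denoted $\gamma^n$.
\end{defns}

\begin{rmk}
\label{rmk:transfer}
Write $i_n$ for intersection number relative to $Q_n$. The following properties are immediate from Theorem~\ref{thm:limit}~b).
\begin{enumerate}[a)]
\item $(\vphi\gamma)^n=g(\gamma^n)$, and $\gamma^{n+1}$ is isotopic to $\gamma^n$ relative to $Q_n$.
\item $i_n(\gamma^n,\beta^n)\le\#(\gamma\cap\beta)$.
\item If $\gamma$ bounds a closed disk $B$, then every curve in the class $\gamma^n$ bounds a disk $B'$ with $B'\cap Q_n=\iota^{-1}(B)\cap Q_n$, such that $\beta^n$ has a representative disjoint from $B'$ whenever $\beta$ is disjoint from $B$.
\end{enumerate}
\end{rmk}

\section{Teichm\"uller structure of the limits}
\label{sec:structure}

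\subsection{Statement of results}

\begin{thm}
\label{thm:main}
Let $f$ be a $C^r$ diffeomorphism of $S$, $r>1$, with $\htop(f)=\log\lambda>0$, and let $\mu$ be an ergodic measure of maximal entropy. Let $Q_1\sbs Q_2\sbs\cdots$ be finite invariant sets with $\supp\mu$ contained in the closure of $Q_\infty$. Suppose either that $S$ is a sphere, or that $f$ is pseudo-Anosov relative to every $Q_n$.

Then there are a branch, of some period $p$, and an ergodic component $\mu_0$ of $\mu$ for $g=f^p$, such that every limit $\vphi\co X\to X$ of the branch has the following properties.
\begin{enumerate}[a)]
\item $\htop(\vphi)=\htop(g)$, $K(\vphi)=\lambda^{2p}$, and $\lambda_n\to\lambda^p$.
\item $\vphi$ is a Teichm\"uller map with stretch factor $\lambda^p$ of a quadratic differential $q$ with $\int|q|=1$.
\item The limit
\[\Phi(x)=\lim_{y\to x,\ y\in Q_\infty}\iota(y)\]
exists for $\mu_0$-almost every $x$, and defines an isomorphism from $(S,g,\mu_0)$ to $(X,\vphi,|q|)$.
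\item On $\{q\ne0\}$, the images under $e_n$ of the unstable and stable directions of $\vphi_n$ converge in measure to the horizontal and vertical directions of $q$.
\item There are a set $H'\sbs S$ and functions $\xi$ and $\eta$ on it, chosen in terms of $f$ and $\mu$ alone, such that $\mu_0(H')>0$ and, for some constants $t,t'>0$,
\[|\Re\sqrt q|=t\,|d(\xi\circ\Phi^{-1})|\quad\text{and}\quad|\Im\sqrt q|=t'\,|d(\eta\circ\Phi^{-1})|\]
at $|q|$-almost every point of $\Phi(H')$. Here $d$ denotes the approximate differential.
\end{enumerate}
\end{thm}

\begin{rmk}
If $f$ is $C^\infty$ then $\mu$ exists~\cite{Newhouse}. Its support lies in the closure of the set of hyperbolic periodic points~\cite{Katok}, so the theorem applies to any exhaustion of these points. If the classes are pseudo-Anosov then there is only one branch, $p=1$, $\mu_0=\mu$, and $\iota$ is injective. Part e) says that the flat structure of the limit is independent of the subsequence, apart from the scales of the two coordinates.
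\end{rmk}

\subsection{Examples}

\begin{example}
Let $f$ be an Anosov diffeomorphism of the torus. Then every $\vphi_n$ is the linear model of $f$, and $\Phi$ is a conjugacy to that model. The measure $\mu$ is usually singular, so the absolute continuity of $\Phi_*\mu$ is a property of the new conformal structure.
\end{example}

\begin{example}
Let $f$ be an orientation-preserving H\'enon map of positive entropy, modified near infinity so as to be a $C^\infty$ diffeomorphism of the sphere. Theorem~\ref{thm:main} applies with no hyperbolicity or dissipation assumption, and for any order of enumeration of the periodic orbits.
\end{example}

\subsection{Proof of Theorem~\ref{thm:main}}

The letters $c$ and $C$ denote positive constants which may change from line to line. They never depend on $n$, or on the curves, scales, and numbers of iterates being considered.

\subsubsection{Flat coordinates for $\mu$}

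The only input from smooth ergodic theory is the following description of the first return map to an element of Sarig's Markov partition~\cite[\S\S4, 6, 10, 11]{Sarig}. A related construction is given in~\cite{CLP}.

\begin{thm}
\label{thm:sarig}
There are a smooth chart $U=[-1,1]^2$ in $S$, a Borel set $H\sbs U$ with $\mu(H)>0$ whose points return to $H$ infinitely often in both directions, and $C^1$ arcs $W^u(x)$, $W^s(x)$ through each $x\in H$, called \emph{leaves}, with the following properties.
\begin{enumerate}[a)]
\item Unstable leaves are graphs of functions $[-1,1]\to(-1,1)$ with slope less than $1/2$ in absolute value, and so are stable leaves when the coordinates are exchanged. Two leaves of the same kind are equal or disjoint, and two leaves of different kinds meet in a point of $H$.
\item The diameters of $f^k(W^s(x))$ and $f^{-k}(W^u(x))$ tend to $0$ uniformly as $k\to\infty$.
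\item Let $F$ be the first return map to $H$. There is a countable partition of $H$ into sets $H_i$, on each of which the return time is a constant $\tau_i$. Each $H_i$ is the intersection of $H$ with a union of stable leaves, each $F(H_i)$ is the intersection of $H$ with a union of unstable leaves, and for $x\in H_i$,
\begin{align*}
F(W^u(x)\cap H_i)&=W^u(Fx)\cap H,\\
F(W^s(x)\cap H)&=W^s(Fx)\cap F(H_i).
\end{align*}
In both cases, $f^{\tau_i}$ maps the arc of leaf between two points onto the arc of leaf between their images.
\end{enumerate}
\end{thm}

For a word $w=i_0\cdots i_m$, write $|w|=\sum_j\tau_{i_j}$ and $H_w=\bigcap_jF^{-j}(H_{i_j})$. Then c) holds for $H_w$ and $f^{|w|}$. By b), $W^u(x)\cap H_w$ shrinks to $x$ as $w$ runs through the initial words of the itinerary of $x$. Thus stable leaves correspond bijectively to the forward itineraries which occur, and similarly unstable leaves correspond to backward itineraries. The two-sided cylinders about $x$ shrink to $x$. There are at least two letters, since $\mu$ has positive entropy.

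A \emph{rectangle} is a closed disk in $U$ bounded by arcs of two stable leaves (its vertical sides) and two unstable leaves (its horizontal sides).

\begin{lem}
\label{lem:strips}
Let $R$ be a rectangle. For each word $w$ there is a rectangle $R_w$ such that $f^{|w|}(R_w)$ is a rectangle and:
\begin{enumerate}[a)]
\item the horizontal sides of $R_w$ lie on the same leaves as those of $R$, and its vertical sides lie on leaves through $H_w$;
\item the vertical sides of $f^{|w|}(R_w)$ lie on the same leaves as those of $R$, and its horizontal sides lie on leaves through $f^{|w|}(H_w)$.
\end{enumerate}
If $w\ne w'$ and $|w|=|w'|$, then $R_w$ and $R_{w'}$ are disjoint.
\end{lem}
\begin{proof}
Theorem~\ref{thm:sarig}~c) gives two rectangles with the stated sides such that $f^{|w|}$ maps the boundary of the first onto that of the second. The interiors correspond too, because a diffeomorphism preserves corners of angle less than $\pi$.

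Suppose that $|w|=|w'|=k$ and that $R_w$ meets $R_{w'}$. Then their lower sides meet. The images of these sides under $f^k$ are intersecting arcs of unstable leaves which join the same two stable leaves, and so they coincide. Hence a corner belongs to $H_w\cap H_{w'}$, and both words record its itinerary up to time $k$.
\end{proof}

Let $\mu_H$ be the normalized restriction of $\mu$ to $H$. The next lemma is the usual description of a measure of maximal entropy in terms of first returns.

\begin{lem}
\label{lem:bernoulli}
$\mu_H(H_w)=\lambda^{-|w|}$ for every word $w$. In particular $H\sbs\supp\mu$, and $\mu_H$ is the product of non-atomic probability measures on the sets of stable and unstable leaves.
\end{lem}
\begin{proof}
Choose a rectangle $R$ with a point $x\in H$ in its interior. Let $v$ and $v'$ be long words read from the future and from the past of $x$. Then the rectangles $R_w$ with $w=vuv'$ and $|w|=k$, together with their images, lie in $R$ and form a topological horseshoe for $f^k$. There are therefore at most $\lambda^k$ of them. So the number of all words $u$ with $|u|=k$ is $O(\lambda^k)$, which implies that $\sum_i\lambda^{-\tau_i}\le1$.

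Write $p_i=\mu_H(H_i)$. The partition $\{H_i\}$ generates, so Abramov's formula and Gibbs' inequality give
\[\log\lambda\sum p_i\tau_i=h_{\mu_H}(F)\le-\sum p_i\log p_i\le\log\lambda\sum p_i\tau_i<\infty.\]
Equality means that the letters are independent and that $p_i=\lambda^{-\tau_i}$.
\end{proof}

\begin{defns}[$\xi$, $\eta$, $H'$]
For $y\in U$, let $\xi(y)$ be the measure of the set of stable leaves passing to the left of $y$, and let $\eta(y)$ be the measure of the set of unstable leaves passing below $y$. Let $H'=H\cap\{1/3<\xi,\eta<2/3\}$.
\end{defns}

Since the leaves of each kind are disjoint and the measures have no atoms, $\xi$ and $\eta$ are continuous, and $(\xi,\eta)$ takes $\mu_H$ to Lebesgue measure on $[0,1]^2$.

\begin{lem}\mbox{}
\label{lem:coordinates}
\begin{enumerate}[a)]
\item Almost every $x\in H$ is the only point of $U$ with coordinates $(\xi(x),\eta(x))$.
\item Let $T=\gcd\{\tau_i\}$. There is $c>0$ such that, for any open intervals $I,J\sbs[0,1]$ and all sufficiently large $k\in T\N$, there are at least $c|I||J|\lambda^k$ words $w$ with $|w|=k$, $\xi(H_w)\sbs I$, and $\eta(f^kH_w)\sbs J$.
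\end{enumerate}
\end{lem}
\begin{proof}
a) For almost every $x$, each cylinder about $x$ contains a positive measure of stable leaves on both sides of $W^s(x)$, and likewise for unstable leaves. So $x$ lies in arbitrarily small rectangles such that $\xi\ne\xi(x)$ on the vertical sides and $\eta\ne\eta(x)$ on the horizontal sides. Any point with the same coordinates as $x$ lies in all of them.

b) Choose finitely many words $v$, with the same number of letters, such that $\xi(H_v)\sbs I$ and $\sum\lambda^{-|v|}\ge|I|/2$. Choose words $v'$ in the same way with $\eta(f^{|v'|}H_{v'})\sbs J$. By the renewal theorem, the number of words $u$ with $|u|=k\in T\N$ is asymptotic to $T\lambda^k/\sum p_i\tau_i$. It remains to count the words $vuv'$.
\end{proof}

\begin{defns}[$\Omega$, $\Psi$, $d$, $\ell_\delta$]
Let $\Omega$ be the sphere obtained from the square $[1/4,3/4]^2$, with the supremum metric, by collapsing its boundary to a point $*$. Define a continuous map $\Psi\co S\to\Omega$ to be $(\xi,\eta)$ on $U_0=\{1/4<\xi,\eta<3/4\}$ and $*$ elsewhere. Let $d$ be the semi-metric on $S$ pulled back from $\Omega$.

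For a curve $\alpha\sbs S$ and $\delta\in(0,1)$, let $\ell_\delta(\alpha)$ be $\delta$ times the greatest number of subarcs of $\alpha$ which have disjoint interiors and $d$-diameter at least $\delta$.
\end{defns}

Thus $\ell_\delta$ measures length in the flat coordinates, ignoring features smaller than $\delta$.

\subsubsection{Crossing numbers}

\begin{defns}[Quadrilateral, crossing numbers, crossing]
A \emph{quadrilateral} is a closed disk $A\sbs S$ bounded by four $C^1$ sides, alternately called horizontal and vertical, whose corners lie in $Q_\infty$ and whose boundary is otherwise disjoint from $Q_\infty$.

Suppose that $Q_n$ contains the corners, and put a curve $\alpha$ in minimal position with the sides relative to $Q_n$. Let $a_n(\alpha;A)$ be the number of components of $\alpha\cap A$ which join the two vertical sides, and $b_n(\alpha;A)$ the number which join the two horizontal sides. Both are zero if $\alpha$ is inessential.

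$A$ \emph{crosses} $B$ if each horizontal side of $A$ meets each vertical side of $B$ exactly once, transversely, while the vertical sides of $A$ are disjoint from $B$ and the horizontal sides of $B$ are disjoint from $A$.
\end{defns}

By (M3), crossing numbers can be computed after making $\alpha$ and the sides geodesic. They therefore depend only on the class of $\alpha$, and are unchanged when $f$ is applied to both $\alpha$ and $A$. Since an arc joining the vertical sides meets every arc joining the horizontal sides,
\begin{equation}
\label{eq:product}
i_n(\alpha,\beta)\ge a_n(\alpha;A)\,b_n(\beta;A).
\end{equation}

If $A$ crosses $B$ then their sides are in minimal position, and can be made geodesic together. An arc in $A$ joining its vertical sides contains an arc in $B$ joining the vertical sides of $B$, and symmetrically for horizontal sides. Hence
\begin{equation}
\label{eq:monotone}
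\begin{aligned}
a_n(\alpha;B)&\ge\textstyle\sum_ja_n(\alpha;A_j)&&\text{if the $A_j$ are disjoint and cross $B$,}\\
b_n(\alpha;A)&\ge\textstyle\sum_jb_n(\alpha;B_j)&&\text{if the $B_j$ are disjoint and $A$ crosses each.}
\end{aligned}
\end{equation}

The corners of a rectangle lie in $\supp\mu$, and $Q_\infty$ is countable. Every rectangle can therefore be made into a quadrilateral by an arbitrarily $C^1$-small perturbation.

Call a quadrilateral \emph{admissible} if it lies in $\{1/8<\xi,\eta<7/8\}$ and its sides are graphs over the appropriate axes with slopes less than $1$ in absolute value. It \emph{spans} a product $I\times J$ of non-empty open intervals if $I$ lies between the $\xi$-images of its vertical sides, and $J$ lies between the $\eta$-images of its horizontal sides. Fix an admissible quadrilateral $D\sbs U_0$ which spans some $I_D\times J_D$, and abbreviate
\[a_n(\alpha)=a_n(\alpha;D),\qquad b_n(\alpha)=b_n(\alpha;D).\]

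\begin{lem}
\label{lem:growth}
There is $c>0$ with the following property. Let $A_j$ be finitely many admissible quadrilaterals, spanning $I_j\times J_j$. Suppose that the $I_j$ are disjoint and have length at least $\delta$. Then for every sufficiently large $k\in T\N$, every $n$ which is sufficiently large in terms of $k$, and every curve $\alpha\sbs S\setminus Q_n$,
\[a_n(f^k\alpha)\ge c\,\delta\lambda^k\sum_ja_n(\alpha;A_j).\]
If instead the $J_j$ are disjoint and have length at least $\delta$, then likewise $b_n(f^{-k}\alpha)\ge c\,\delta\lambda^k\sum_jb_n(\alpha;A_j)$.
\end{lem}
\begin{proof}
Let $R$ be a rectangle whose vertical sides have $\xi<1/8$ and $\xi>7/8$, and whose horizontal sides have $\eta<1/8$ and $\eta>7/8$. For each $j$, take the words $w$ given by Lemma~\ref{lem:coordinates}~b) for the intervals $I_j$ and $J_D$. By Lemma~\ref{lem:strips} the rectangles $R_w$, for all $j$ together, are disjoint. A horizontal and a vertical graph with slopes less than $1$ meet at most once, and do so transversely. It follows that $A_j$ crosses $R_w$ and that $f^k(R_w)$ crosses $D$.

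These properties persist when the $R_w$ are perturbed to quadrilaterals $V_w$. Once $Q_n$ contains all of the corners, (\ref{eq:monotone}) gives
\[a_n(f^k\alpha)\ge\sum_wa_n(f^k\alpha;f^kV_w)=\sum_wa_n(\alpha;V_w)\ge c\,\delta\lambda^k\sum_ja_n(\alpha;A_j).\]
For the second statement use the intervals $I_D$ and $J_j$, so that $D$ crosses $V_w$ and $f^k(V_w)$ crosses $A_j$.
\end{proof}

\begin{lem}
\label{lem:grid}
There is $C>0$ with the following property. Given $\delta\in(0,1)$, for every sufficiently large $k\in T\N$ and every $n$ which is sufficiently large in terms of $k$, each class of curves relative to $Q_n$ has a representative $\alpha$ with
\[\ell_\delta(\alpha)\le C\lambda^{-k}\left(a_n(f^k\alpha)+b_n(f^{-k}\alpha)\right).\]
\end{lem}
\begin{proof}
Choose disjoint admissible quadrilaterals $A_j$, the \emph{columns}, which run from $\{\eta<1/5\}$ to $\{\eta>4/5\}$ and span disjoint $\xi$-intervals of length at least $\delta/32$. Arrange that $\xi(A_j)\sbs[1/4,3/4]$, and that every subinterval of $[1/4,3/4]$ of length $\delta/2$ contains some $\xi(A_j)$ in its interior. Choose \emph{rows} $B_j$ in the same way with the coordinates exchanged. Every row crosses every column, so by (M3) each essential class has a representative $\alpha$ in minimal position with all of them. (An inessential class has a representative with $\ell_\delta=0$.)

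An arc of $d$-diameter at least $\delta$ has a subarc in the closure of $U_0$ along which $\xi$ or $\eta$ varies by at least $\delta/2$. This subarc passes from one vertical side of a column to the other, or from one horizontal side of a row to the other. Hence
\[\ell_\delta(\alpha)\le\delta\sum_ja_n(\alpha;A_j)+\delta\sum_jb_n(\alpha;B_j),\]
and the result follows from Lemma~\ref{lem:growth}.
\end{proof}

\subsubsection{The choice of branch}

By Lemma~\ref{lem:growth}, applied to $D$ itself, there is $k_0\in T\N$ such that, for all large $n$ and all $\alpha$,
\begin{equation}
\label{eq:doubling}
a_n(f^{k_0}\alpha)\ge2a_n(\alpha)\qquad\text{and}\qquad b_n(f^{-k_0}\alpha)\ge2b_n(\alpha).
\end{equation}
Let $\gamma_0$ be the boundary of a rectangle $R_0\sbs U_0$ which crosses $D$, such that both components of $R_0\setminus D$ have positive $\mu_H$-measure. Choose it so that the values of $\xi$ on its vertical sides and of $\eta$ on its horizontal sides are not taken on $Q_\infty$.

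For large $n$ both components of $R_0\setminus D$ contain points of $Q_n$. Then $\gamma_0$ forms no bigons with the sides of $D$, and $a_n(\gamma_0)=2$. By~(\ref{eq:doubling}), the intersection numbers of the iterates of $\gamma_0$ with a side of $D$ grow exponentially. By (M2), there is a pseudo-Anosov component off which $\gamma_0$ cannot be isotoped. The hypotheses of the theorem ensure that it is spanning, so it begins a branch by Lemma~\ref{lem:carry}. This is the required branch.

Every member of the branch contains a curve which intersects $\gamma_0$ essentially. Renumber so that the branch starts at $n=1$ and has constant period $p$. By (M2) there is a curve $\alpha_*\sbs\Sigma_1$ with
\begin{equation}
\label{eq:alpha}
i_1(\alpha_*,\gamma_0)>0\qquad\text{and}\qquad i_1(g^j\alpha_*,\gamma_0)\to\infty\text{ as }|j|\to\infty.
\end{equation}
By the choice of its sides, $\gamma_0$ is the core of an annulus $\cA\sbs S\setminus Q_1$ whose two boundary curves are at $d$-distance at least $\delta_0$, for some $\delta_0\in(0,1)$. Any curve $\alpha\sbs S\setminus Q_1$ traverses $\cA$ at least $i_1(\alpha,\gamma_0)$ times, so
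\begin{equation}
\label{eq:annulus}
\ell_{\delta_0}(\alpha)\ge\delta_0\,i_1(\alpha,\gamma_0).
\end{equation}

Fix a multiple $k_1$ of $k_0p$ which is large enough for Lemma~\ref{lem:grid} with $\delta=\delta_0$. Let $\vphi\co X\to X$ be any limit of the branch, and write
\[G=f^{k_1},\qquad\psi=\vphi^{k_1/p},\qquad\kappa=\lambda^{k_1}.\]
Since $\lambda_n\le\lambda^p$, one has $K(\vphi)\le\lambda^{2p}$ and $K(\psi)\le\kappa^2$. By~(\ref{eq:annulus}) and Lemma~\ref{lem:grid}, for all large $n$ and every curve $\alpha\sbs S\setminus Q_n$,
\begin{equation}
\label{eq:barrier}
a_n(G\alpha)+b_n(G^{-1}\alpha)\ge c\,i_1(\alpha,\gamma_0).
\end{equation}

\subsubsection{Comparison with lengths in $X$}

The next lemma connects the two surfaces. Its point is that the constants do not depend on $n$, although nothing is known about the geometry of the markings $h_n$.

\begin{lem}
\label{lem:length}
There are $C>0$ and $j_1\ge1$ such that, for all large $n$ and every curve $\gamma\sbs X\setminus\iota(Q_\infty)$,
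\[a_n(\gamma^n)\le C\,|\psi^{j_1}\gamma|\qquad\text{and}\qquad b_n(\gamma^n)\le C\,|\psi^{-j_1}\gamma|.\]
\end{lem}
\begin{proof}
Let $(\alpha_s)_{s\in[0,1]}$ be a smooth foliation of an annulus in $X\setminus\iota(Q_1)$ by curves isotopic to $h_1(\alpha_*)$. Ignore the countably many of them which meet $\iota(Q_\infty)$, so that $\alpha_s^n$ is defined, and $\alpha_s^1$ is the class of $\alpha_*$. For any curve $\gamma$ and any integer $j$, the coarea formula gives
\begin{equation}
\label{eq:crofton}
\int_0^1\#(\gamma\cap\alpha_s)\rmd s\le C|\gamma|,\qquad\int_0^1|\psi^j\alpha_s|\rmd s\le C\int_X\|D\psi^j\|\le C\kappa^{|j|}.
\end{equation}
Fix $n$ for which (\ref{eq:doubling}) and (\ref{eq:barrier}) hold, and put
\[u_j=\int_0^1a_n(G^j\alpha_s^n)\rmd s,\qquad v_j=\int_0^1b_n(G^j\alpha_s^n)\rmd s.\]
These are finite, since only finitely many classes $\alpha_s^n$ occur. They have three properties.
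\begin{enumerate}[a)]
\item By (\ref{eq:doubling}), $v_j\to0$ as $j\to+\infty$, and $u_j\to0$ as $j\to-\infty$.
\item By (\ref{eq:barrier}), $u_{j+1}+v_{j-1}\ge2\omega_j$, where $\omega_j=\frac c2\,i_1(G^j\alpha_*,\gamma_0)$. The numbers $\omega_j$ are independent of $n$, and tend to infinity with $|j|$ by~(\ref{eq:alpha}).
\item By (\ref{eq:product}), Remark~\ref{rmk:transfer}, and (\ref{eq:crofton}),
\[u_{j+2}\,v_{j-1}\le\int_0^1\!\!\int_0^1\#(\psi^3\alpha_s\cap\alpha_{s'})\rmd s'\rmd s\le C_0,\]
where $C_0$ is independent of $n$ and $j$.
\end{enumerate}
Choose $j_0$, independent of $n$, such that $\omega_j>\max(1,\sqrt{C_0})$ whenever $|j|\ge j_0$. Suppose that $v_{j-1}\ge\omega_j$ for some $j\ge j_0$. Then $u_{j+2}<\omega_{j+1}$ by c), and so $v_j\ge\omega_{j+1}$ by b). By induction $v_j\to\infty$, contradicting a). Hence $v_{j_0-1}<\omega_{j_0}$, and b) gives $u_{j_1}\ge1$ for $j_1=j_0+1$. Symmetrically, $v_{-j_1}\ge1$.

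Using (\ref{eq:product}), Remark~\ref{rmk:transfer}, and (\ref{eq:crofton}) once more,
\[a_n(\gamma^n)\le a_n(\gamma^n)\,v_{-j_1}\le\int_0^1\#(\psi^{j_1}\gamma\cap\alpha_s)\rmd s\le C\,|\psi^{j_1}\gamma|.\]
The bound for $b_n$ follows in the same way from $u_{j_1}\ge1$.
\end{proof}

For a curve $\gamma\sbs X\setminus\iota(Q_\infty)$, define
\[\|\gamma\|=\liminf_{k\to\infty}\,\kappa^{-k}\left(|\psi^k\gamma|+|\psi^{-k}\gamma|\right).\]

\begin{lem}
\label{lem:shadow}
Suppose that $\|\gamma\|<\infty$. Then there are $n_i\to\infty$ and curves $\gamma_i$ in the classes $\gamma^{n_i}$ such that $\Psi(\gamma_i)$ converges in the Hausdorff metric to a compact set $Z(\gamma)\sbs\Omega$ with zero area and diameter at most $C\|\gamma\|$.
\end{lem}
\begin{proof}
Let $\delta_i\to0$. By Lemmas~\ref{lem:grid} and~\ref{lem:length}, if $k$ and then $n$ are large, the class $\gamma^n$ has a representative with
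\[\ell_{\delta_i}\le C\kappa^{-k}\left(|\psi^{k+j_1}\gamma|+|\psi^{-k-j_1}\gamma|\right).\]
So $n_i$ and $\gamma_i$ can be chosen with $\ell_{\delta_i}(\gamma_i)\le C\|\gamma\|+\delta_i$. Pass to a subsequence along which $\Psi(\gamma_i)$ converges.

An arc of $d$-diameter at least $\delta\ge\delta_i$ contains $\lfloor\delta/\delta_i\rfloor$ subarcs with disjoint interiors and $d$-diameter at least $\delta_i$. Hence $\ell_\delta(\gamma_i)\le2\ell_{\delta_i}(\gamma_i)$, which gives the bound on the diameter. Moreover, $\gamma_i$ can be cut into at most $1+\ell_\delta(\gamma_i)/\delta$ arcs of $d$-diameter at most $\delta$. For every $\delta$, the limit is therefore covered by $O(1/\delta)$ sets of diameter at most $\delta$, and so has zero area.
\end{proof}

Let $\rho$ be the function given by Lemma~\ref{lem:ergodic} for $\psi$, and let $B(z;r)$ denote the open disk of radius $r$ about $z\in X$. For small $r$, Fatou's lemma, the coarea formula, and Lemma~\ref{lem:ergodic} give
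\[\int_r^{2r}\|\partial B(z;s)\|\rmd s\le2\int_{B(z;2r)}\rho\le Cr\Big(\int_{B(z;2r)}\rho^2\Big)^{1/2}.\]
Hence there is a circle $\gamma$ about $z$, with radius in $(r,2r)$ and disjoint from $\iota(Q_\infty)$, such that
\begin{equation}
\label{eq:circle}
\|\gamma\|^2\le C\int_{B(z;2r)}\rho^2.
\end{equation}

\begin{lem}[Modulus of continuity]
\label{lem:modulus}
Let $Y$ be the closure of $\iota(Q_\infty)$. There is a continuous map $\Xi\co Y\to\Omega$ with $\Xi\circ\iota=\Psi$ on $Q_\infty$, such that for all $z\in X$ and all small $r$,
\begin{equation}
\label{eq:modulus}
\big(\diam\Xi(Y\cap B(z;r))\big)^2\le C\int_{B(z;2r)}\rho^2.
\end{equation}
\end{lem}
\begin{proof}
Let $\gamma$ be a circle satisfying~(\ref{eq:circle}), and let $B$ be the small closed disk which it bounds. It is enough to show that $\iota^{-1}(B)$ has $d$-diameter at most $C\|\gamma\|$, for then $\Psi\circ\iota^{-1}$ is well defined and uniformly continuous, and its extension satisfies~(\ref{eq:modulus}). Since $d$ is bounded, $\|\gamma\|$ may be assumed to be smaller than any fixed positive constant.

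Take $\gamma_i$ and $Z(\gamma)$ from Lemma~\ref{lem:shadow}, and let $\veps>0$ be small. The $\Psi$-preimage of a neighborhood of $Z(\gamma)$ lies in a set $M$ of $d$-diameter at most $C(\|\gamma\|+\veps)<\delta_0$ whose complement in $S$ is connected. Indeed, $M$ can be taken to be the complement of a rectangle if $Z(\gamma)$ comes within $\diam Z(\gamma)+\veps$ of $*$, and to be a rectangle otherwise. For large $i$, one has $\gamma_i\sbs M$.

Let $B_i$ be the disk bounded by $\gamma_i$ which is given by Remark~\ref{rmk:transfer}~c). Since $r$ is small, $B$ misses one of the curves $\alpha_s$ from the proof of Lemma~\ref{lem:length}, and so $\alpha_s^{n_i}$ has a representative outside $B_i$. By (\ref{eq:alpha}) and (\ref{eq:annulus}), this representative has $d$-diameter at least $\delta_0$, and is therefore not contained in $M$.

The connected set $S\setminus M$ thus misses $\partial B_i$ and contains a point outside $B_i$. Hence $B_i\sbs M$, so that $\iota^{-1}(B)\cap Q_{n_i}\sbs M$. Now let $i\to\infty$ and then $\veps\to0$.
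\end{proof}

\subsubsection{Completion of the proof}

Let $\mu_0$ be an ergodic component of $\mu$ for $g$ with $\mu_0(H')>0$. There are at most $p$ components, so $\mu_0\ll\mu$. Write $\Lambda=\lambda^p$.

\medskip\noindent\emph{Existence of $\Phi$.} By~(\ref{eq:circle}) there is a countable family of circles $\gamma$, with $\|\gamma\|<\infty$, such that any two points of $X$ are separated by one of them. The sets $Z(\gamma)$ have zero area, so for almost every $x\in H'$ the point $\Psi(x)$ lies in none of them.

Fix such an $x$ and a circle $\gamma$ in the family. Some connected neighborhood of $x$ misses $\gamma_i$ for all large $i$. By Remark~\ref{rmk:transfer}~c), all of the points of $Q_\infty$ in this neighborhood are sent by $\iota$ to the same side of $\gamma$. So $\iota(y)$ has at most one accumulation point as $y\to x$. It has at least one, since $x\in\supp\mu$.

The set on which $\Phi$ is defined is $g$-invariant, and so has full $\mu_0$-measure. On this set $\Phi$ is continuous, $\Phi\circ g=\vphi\circ\Phi$, and $\Xi\circ\Phi=\Psi$.

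\medskip\noindent\emph{Injectivity.} If $\Phi(x)=\Phi(x')$, then $\Psi(g^jx)=\Psi(g^jx')$ for every $j$. For $\mu_0$-almost every $x$, some $g^jx$ is a point of $H'$ to which Lemma~\ref{lem:coordinates}~a) applies, and then $x'=x$. So $\Phi$ is an isomorphism from $(g,\mu_0)$ to $(\vphi,\nu)$, where $\nu=\Phi_*\mu_0$. In particular $\nu$ is ergodic.

\medskip\noindent\emph{Absolute continuity.} Let $\nu'=\Phi_*(\mu_H|_{H'})$. Since $(\xi,\eta)$ takes $\mu_H$ to Lebesgue measure, (\ref{eq:modulus}) gives
\[\nu'(B(z;r))\le C\int_{B(z;2r)}\rho^2.\]
Cover a compact set by disks of radius $r$ whose doubles have bounded overlap, and let $r\to0$. This shows that $\nu'$ has a density which is at most $C\rho^2$. The iterates of $\Phi(H')$ have full $\nu$-measure and $\vphi$ preserves null sets, so $\nu$ is absolutely continuous.

\medskip\noindent\emph{The quadratic differential.} Let $E$ be the set where $K_{\vphi^j}=\Lambda^{2j}$ for all $j\ge1$. Distortion is submultiplicative and $K(\vphi)\le\Lambda^2$. Hence, up to null sets, $\vphi(E)\sbs E$ and $\{\rho>0\}\sbs E$. So $\nu(E)>0$, and $\nu(E)=1$ by ergodicity. In particular $K(\vphi)=\Lambda^2$, and a) follows from Theorem~\ref{thm:limit}~c).

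At almost every $z\in E$ one has $K_{\vphi^2}(z)=K_\vphi(z)K_\vphi(\vphi z)$. This equality forces $D\vphi$ to take its most expanded direction at $z$ to its most expanded direction at $\vphi(z)$, and likewise for the orthogonal directions. Let $q$ be the quadratic differential with $|q|=\nu$ whose horizontal direction is the most expanded one. In the metric $|q|$, the derivative of $\vphi$ is diagonal, with determinant $1$ and distortion $\Lambda^2$. This proves b) and c).

Part d) follows from Lemma~\ref{lem:strebel}. For since $K(e_n)\to1$, the most and least expanded directions of $e_n\vphi_ne_n^{-1}$ become uniformly close to the images of the unstable and stable directions of $\vphi_n$.

\medskip\noindent\emph{Flat coordinates.} Write $\Xi=(\hat\xi,\hat\eta)$ near $\Phi(H')$, so that $\hat\xi\circ\Phi=\xi$ and $\hat\eta\circ\Phi=\eta$ on $H'$. By~(\ref{eq:modulus}), $\Xi$ has a finite pointwise Lipschitz constant at each Lebesgue point of $\rho^2$. By Stepanov's theorem~\cite[3.1.8]{Fed}, it is approximately differentiable almost everywhere on $\Phi(H')$, and is Lipschitz on each of countably many sets which cover almost all of $\Phi(H')$. It takes $\nu'$ to Lebesgue measure on a square, so by the area formula its Jacobian is non-zero $\nu'$-almost everywhere.

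Let $x\in H'$, let $g^jx$ be its first return to $H'$ under $g$, and let $w$ be the word with $x\in H_w$ and $|w|=pj$. The map $g^j$ induces a monotone bijection from the stable leaves through $H_w$ to all stable leaves, which multiplies measure by $\Lambda^j$. So for $y\in H_w$,
\[|\xi(g^jy)-\xi(g^jx)|=\Lambda^j\,\big|\xi(H_w)\cap[\xi(x),\xi(y)]\big|.\]
For $\mu_0$-almost every such $x$, the point $\xi(x)$ is a density point of $\xi(H_w)$, and $\Phi(x)$ is a density point of $\Phi(H_w\cap H'\cap g^{-j}H')$. Therefore $(\vphi^j)^*|d\hat\xi|=\Lambda^j|d\hat\xi|$ at $\Phi(x)$.

Write $d\hat\xi=A\Re\sqrt q+B\Im\sqrt q$. By b), the function $|A|$ is invariant under the first return map to $\Phi(H')$, while $|B|$ is multiplied by $\Lambda^{2j}$. Hence $B=0$ by recurrence, and $|A|$ is constant by ergodicity. The constant is positive, because the Jacobian of $\Xi$ is non-zero. The same argument with time reversed applies to $\hat\eta$. This proves e), and completes the proof of Theorem~\ref{thm:main}.
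\qed

\end{document}
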